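\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\IS}{\mathrm{IS}}
\newcommand{\bases}{\mathrm{bases}}
\newcommand{\opt}{\mathrm{opt}}

\title{Almost Fully Polynomial Approximation Schemes for\\
Matchings and Linear Matroids with a Linear Constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

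\begin{document}
\maketitle

\begin{abstract}
We study the optimization of a linear objective over the matchings of a graph,
or over the independent sets or bases of one or two linear matroids, subject to
an additional linear constraint that may not be violated. This family contains
{\sc budgeted matching} and {\sc constrained minimum spanning tree}. The
published approximation schemes for these problems take time exponential in
$1/\eps$. For general matroids, Doron-Arad, Kulik and Shachnai proved that no
fully polynomial scheme exists.

We give a randomized $(1+\eps)$-approximation for the whole family, and for its
generalization to linear matroid parity, in time
$n^{O((\log\log n)^2)}\cdot|I|^{O(1)}$. Here $n$ is the number of elements
divided by $\eps$, and $|I|$ is the input length. The scheme follows from an
exact algorithm that minimizes \emph{binary} weights subject to an equality
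constraint with small coefficients. In particular, minimum-weight exact matching
in general graphs is solved in almost polynomial time, however large the
weights are. The proofs rest on a class of polynomials that we call
\emph{narrow}. We show that the generating polynomial of the near-optimal
solutions is narrow at every scale of the weights, and that every narrow
polynomial can be learned from its values in almost polynomial time.
\end{abstract}

\section{Introduction}

A \emph{matroid} consists of a finite set $E$ and a nonempty family of
\emph{independent} subsets of $E$. The family is closed under taking subsets, and
every independent set can be extended by an element of any larger one. Most
matroids that arise in applications are \emph{linear}: their elements are
vectors, and independence means linear independence. A linear objective can be
optimized in polynomial time over one linear matroid, over the intersection of
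two, and over the matchings of a graph. All three are special cases of linear
matroid parity~\cite{IK22}. Each of them becomes NP-hard once a single linear
constraint is added, since it then contains {\sc knapsack}.

A representative example is {\sc budgeted matching}. The input is a graph in
which every edge has a value and a weight, together with a budget $L$. The goal
is to find a matching of maximum value among those of weight at most $L$.

Let $|I|$ denote the length of an instance $I$. A solution is
\emph{$(1+\eps)$-approximate} if it is feasible and its value is within a factor
$1+\eps$ of the optimum. A \emph{randomized approximation scheme} receives $I$
and $\eps\in(0,1]$ and never outputs an infeasible set. If $I$ is feasible, it
outputs a $(1+\eps)$-approximate solution with probability at least $\frac12$. A
scheme is an \emph{Efficient PTAS} if its running time is
$f(1/\eps)\cdot|I|^{O(1)}$ for some function $f$, and a \emph{Fully PTAS} if $f$
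is a polynomial.

Efficient PTASs are known for {\sc budgeted matching} and {\sc budgeted matroid
intersection}~\cite{DKS23b}, and for all variants with a single
matroid~\cite{HL04,DKS23a,DSS26}. In each of them $f$ is exponential. Doron-Arad,
Kulik and Shachnai~\cite{DKS24} proved that general matroids admit no Fully PTAS.
Their hard instances require exponentially many oracle queries already for
$\eps=|E|^{-O(1)}$. They asked what happens for graphic and linear matroids, and
the corresponding question for matchings goes back to Berger et
al.~\cite{BBGS11}.

We show that for linear matroids, their intersections, and matchings, the
dependence on $1/\eps$ can be made almost polynomial.

\subsection{Our Results}

A \emph{parity system} $\cM$ consists of a finite set $E$ and a pair of vectors
$a_e,b_e\in\F^d$ for each $e\in E$. The field $\F$ is either $\mathbb{Q}$ or a
finite field given explicitly in the input. A set $X\subseteq E$ is
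\emph{independent} if the $2|X|$ vectors $a_e,b_e$ ($e\in X$) are linearly
independent. Let $\IS(\cM)$ be the family of independent sets, and let
$\bases(\cM)$ consist of those of maximum cardinality. There are three standard
examples.
\begin{itemize}
\item For the matchings of a graph, let $a_e,b_e$ be the unit vectors of the
endpoints of $e$.
\item For the common independent sets of two linear matroids, place their
representations $(a_e)$ and $(b_e)$ on disjoint sets of coordinates.
\item For one linear matroid, intersect it with itself.
\end{itemize}

We use the classification of~\cite{DKS24}. Let $P=(\opt,\cF,\triangleleft)$ be a
triple in $\{\max,\min\}\times\{\IS,\bases\}\times\{\le,\ge\}$. An instance of
$P$-{\sc parity optimization with a linear constraint} ($P$-POL) consists of a
parity system $\cM$, functions $v,w:E\to\mathbb{Q}_{\ge0}$, and a bound
$L\in\mathbb{Q}_{\ge0}$, all written in binary. Writing
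$v(X)=\sum_{e\in X}v(e)$, the problem is
\[
\opt\ v(X)\quad\text{s.t.}\quad X\in\cF(\cM),\ \ w(X)\triangleleft L .
\]
Logarithms are to base $2$. For $n\ge4$ let
\[
\tau(n)=n^{(\log\log n)^2}.
\]

\begin{theorem}\label{thm:main}
For every $P$ there is a randomized approximation scheme for
$P$-\textnormal{POL} with running time
$\tau(4+|E|/\eps)^{O(1)}\cdot|I|^{O(1)}$.
\end{theorem}

Table~\ref{tab:results} lists some special cases. The scheme is not a Fully PTAS,
since the exponent of $n=|E|/\eps$ is $O((\log\log n)^2)$ rather than a constant.

\begin{table}[ht]
\centering\small
\begin{tabular}{lll}
\toprule
Problem & Previous Results & This Paper\\
\midrule
Budgeted matching & Efficient PTAS \cite{DKS23b} & $n^{O((\log\log n)^2)}$\\
Budgeted linear matroid intersection & Efficient PTAS \cite{DKS23b} & $n^{O((\log\log n)^2)}$\\
Budgeted perfect matching & Bicriteria scheme \cite{PY00} & $n^{O((\log\log n)^2)}$\\
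Budgeted linear matroid parity & Bicriteria scheme \cite{CGM92,PY00} & $n^{O((\log\log n)^2)}$\\
One linear matroid, all variants & Efficient PTAS \cite{HL04,DSS26} & $n^{O((\log\log n)^2)}$\\
\bottomrule
\end{tabular}
\caption{Consequences of Theorem~\ref{thm:main}, with $n=|E|/\eps$ and a factor
$|I|^{O(1)}$ omitted. A bicriteria scheme may violate the budget by a factor
$1+\eps$. Our algorithms are randomized and never violate it.}
\label{tab:results}
\end{table}

We derive Theorem~\ref{thm:main} from an exact algorithm for the next problem.

\begin{definition}
An instance of {\sc minimum exact parity (MEP)} consists of a parity system on
$E$, functions $c:E\to\{0,\dots,\Delta\}$ and $w:E\to\mathbb{Z}$, and numbers
$k,B\in\N$. A \emph{solution} is an independent set $X$ with $|X|=k$ and
$c(X)=B$. The goal is to find a solution that minimizes $w(X)$.
\end{definition}

\begin{theorem}\label{thm:exact}
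There is a randomized algorithm for \textnormal{MEP} with running time
$\tau(4+|E|+\Delta)^{O(1)}\cdot|I|^{O(1)}$, where $w$ is written in binary. It
outputs either a solution or ``none''. If a solution exists, it outputs an
optimal one with probability at least $\frac9{10}$.
\end{theorem}

\subsection{Technical Contribution}

The solutions of an MEP instance are the monomials of a polynomial that is easy
to evaluate~\cite{Lov79,CGM92}. After multiplying each variable $y_e$ by
$t^{w(e)}$, the optimum is the lowest power of $t$ that occurs. However, the
degree in $t$ is then exponential. We therefore read the weights one bit at a
time. At each scale it suffices to keep the monomials whose weight is within
$|E|$ of the minimum, and a circuit for them yields a circuit for the next scale.
Done naively, every bit multiplies the size of the circuit by a polynomial
factor. We prevent this growth by \emph{learning a new circuit from the values of
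the old one} after every bit.

Learning is possible because these polynomials are \emph{narrow}: certain
unbalanced matrices of their partial derivatives have small rank. The rank bound
does not deteriorate as the weights grow. The learning algorithm has three parts.
\begin{enumerate}
\item Small rank gives \emph{rules}, each of which expresses one partial
derivative in terms of earlier ones.
\item The derivatives to which no rule applies are confined to a hierarchy of
shrinking sets of variables. As a result, there are only $n^{O(\log\log n)}$ of
them.
\item The rules can be applied in an order for which every intermediate
derivative is composed of $O(\log\log n)$ pieces from a family of that size.
This lets us carry the derivatives from one point to any other point.
\end{enumerate}

Several ingredients have well-known origins. Bit scaling goes back to Edmonds and
Karp~\cite{EK72}. Ranks of partial derivatives were introduced as a lower bound
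method by Nisan and Wigderson~\cite{NW96}, and unbalanced versions appear
in~\cite{KNS16,LST21}. Our rank bound uses the standard contraction argument
behind Wick's formula. Kayal and Saha~\cite{KS19} turned lower bound methods into
learning algorithms for non-degenerate circuits. We cannot assume non-degeneracy,
since our polynomials are themselves degenerations. Guo et al.~\cite{GKSS19}
recover a polynomial from a differential equation that it satisfies, and ordering
derivatives to separate the free ones from the determined ones is
classical~\cite{Jan20}. Lemma~\ref{lem:clique} is an elementary instance of the
container method~\cite{BMS15,ST15}. Finally, Chatterjee et al.~\cite{CGGR23}
showed that a degeneration of a \emph{single} determinant with rank-one
coefficient matrices is again such a determinant. The equality constraint forces
us to handle degenerations of sums of polynomially many such terms.

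\subsection{Implications of Our Results and Prior Work}

\paragraph{Exact problems with an objective:}
Papadimitriou and Yannakakis~\cite{PY82} introduced {\sc exact matching}, which
asks for a perfect matching with a prescribed number of red edges. It has a
randomized polynomial-time algorithm~\cite{MVV87}, which Camerini et
al.~\cite{CGM92} extended to linear matroid parity. These methods solve MEP in
time polynomial in the \emph{magnitude} of $w$. Their inability to optimize is
pointed out by Eisenbrand et al.~\cite{ERW24}; see also~\cite{ElM23} for weighted
variants of {\sc exact matching}. Theorem~\ref{thm:exact} gives polynomial
dependence on the \emph{bit length} of $w$.

\paragraph{Budgeted Matching and Budgeted Matroid Intersection:}
For graphs and for linear matroids these are cases of $(\max,\IS,\le)$-POL.
Berger et al.~\cite{BBGS11} gave a PTAS for both, which was improved to an
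Efficient PTAS in~\cite{DKS23b}. For $\eps=1/|E|$ these schemes take exponential
time, whereas ours takes $|E|^{O((\log\log|E|)^2)}\cdot|I|^{O(1)}$.

\paragraph{Bases and covering constraints:}
The schemes of~\cite{BBGS11,DKS23b} discard a few elements to restore
feasibility. This is not allowed when the solution must be a perfect matching or
an arborescence, or must satisfy $w(X)\ge L$. Indeed, for general matroids,
{\sc matroid intersection cover} has no Efficient PTAS unless
$\mathrm{FPT}=\mathrm{W}[1]$~\cite{DSS26}. Theorem~\ref{thm:main} covers all these
variants when the matroids are linear.

\paragraph{A single linear matroid:}
{\sc Constrained minimum spanning tree} has a PTAS~\cite{RG96} and an Efficient
PTAS~\cite{HL04}. Doron-Arad, Shachnai and Shmerler~\cite{DSS26} extended the
latter to all single-matroid variants, with running time
$(1/\eps)^{O(1/\eps)}\cdot|I|^{O(1)}$. For suitably encoded general matroids,
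approximation within $1+|I|^{-O(1)}$ is NP-hard~\cite{DKS24}. By
Theorem~\ref{thm:main}, this hardness cannot extend to linear matroids, or even
to linear matroid parity, unless every problem in NP has a randomized algorithm
running in time $\tau(|I|)^{O(1)}$.

\paragraph{Organization:}
Section~\ref{sec:exact} defines narrow polynomials, states the learning theorem,
and uses it to prove Theorem~\ref{thm:exact}. Section~\ref{sec:scheme} proves
Theorem~\ref{thm:main}. Section~\ref{sec:learn} proves the learning theorem, and
Section~\ref{sec:discussion} discusses what remains.

\section{An Algorithm for {\sc minimum exact parity}}\label{sec:exact}

Let $E=\{1,\dots,m\}$ and $y=(y_e)_{e\in E}$. For $X\subseteq E$ write
$y^X=\prod_{e\in X}y_e$ and $\partial^X=\prod_{e\in X}\partial/\partial y_e$. We
write $X+e$ for $X\cup\{e\}$, and $\binom{a}{\le b}$ for
$\sum_{i\le b}\binom ai$. We use the Schwartz--Zippel lemma~\cite{Sch80}: over a
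finite field $\F$, a nonzero polynomial of degree $\delta$ vanishes at a
uniformly random point with probability at most $\delta/|\F|$.

\begin{definition}\label{def:narrow}
Let $f\in\F[y]$ be multilinear. For $U\subseteq E$ and $j\in\N$, let $M_{U,j}(f)$
be the matrix with a row for each $S\subseteq E\setminus U$ with $|S|\le j$, a
column for each $T\subseteq U$, and entries $\partial^{S\cup T}f$. We call $f$
\textbf{$N$-narrow} if for all $U$ and $j$,
\[
\operatorname{rank}_{\F(y)}M_{U,j}(f)\ \le\ N\cdot\binom{2|U|}{\le 2j}.
\]
\end{definition}

The bound does not depend on the number of variables outside $U$. It is
therefore far below both dimensions of the matrix when $j\ll|U|\ll m$. The next
theorem is proved in Section~\ref{sec:learn}. A \emph{circuit} uses the
operations $+,-,\times$ and constants from $\F$.

\begin{theorem}\label{thm:learn}
There are a constant $n_0$, a function $Q$ with $n\le Q(n)\le\tau(n)^{O(1)}$, and
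a randomized algorithm with the following property. Its input is a finite field
$\F$, an integer $n\ge\max\{m,n_0\}$, and a black box that evaluates an
$n$-narrow polynomial $f\in\F[y_1,\dots,y_m]$ at points of $\F^m$. It takes at
most $Q(n)$ steps, counting a field operation or a query as one step. It outputs
a circuit of size at most $Q(n)$, which computes $f$ as a formal polynomial with
probability at least $1-Q(n)/|\F|$.
\end{theorem}

We first show that the polynomials we need are narrow. Suppose that $k\ge1$ and
$a_e,b_e\in\F^{2k}$. For $|X|=k$, let $\det(X)$ be the determinant of the matrix
with columns $a_e,b_e$ ($e\in X$), where each $b_e$ directly follows $a_e$. The
order of the pairs does not matter. Define
\[
g(y)=\sum_{|X|=k}\det(X)\,y^X .
\]
It is well known that $g(y)$ is the Pfaffian of
$\sum_e y_e(a_eb_e^{\top}-b_ea_e^{\top})$~\cite{Lov79,CGM92}. Hence $g$ can be
evaluated with polynomially many field operations.

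\begin{lemma}\label{lem:pfaffian}
The polynomial $g$ is $1$-narrow.
\end{lemma}

\begin{proof}
We may assume that $g\ne0$. We work in the exterior algebra of $V=\F(y)^{2k}$,
and write $\langle\cdot\rangle$ for the coefficient of the standard basis element
of top degree. Let $\alpha_e=a_e\wedge b_e$. These elements commute and square to
zero. Put $\alpha_X=\prod_{e\in X}\alpha_e$ and
$\Omega=\prod_{e\in E}(1+y_e\alpha_e)$. Then $g=\langle\Omega\rangle$ and
\[
\partial^Xg=\Big\langle\alpha_X\wedge\prod_{e\notin X}(1+y_e\alpha_e)\Big\rangle
=\langle\alpha_X\wedge\Omega\rangle .
\]

For $\xi\in V^*$, let $\iota_\xi$ denote contraction with $\xi$. The vector
$\iota_\xi\alpha_e$ lies in the span of $a_e$ and $b_e$, so
$(\iota_\xi\alpha_e)\wedge\alpha_e=0$. By the product rule,
\[
\iota_\xi\Omega=v_\xi\wedge\Omega,\qquad\text{where }
v_\xi=\sum_e y_e\,\iota_\xi\alpha_e\in V .
\]
If $v_\xi=0$, then $\iota_\xi$ annihilates the top component of $\Omega$. This
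component is nonzero, so $\xi=0$. Thus the linear map $\xi\mapsto v_\xi$ is
injective, and every vector of $V$ has the form $v_\xi$.

Fix $U$ and $j$. Let $W$ be the $\F(y)$-space with basis
$\{a'_e,b'_e:e\in U\}$. Let $\pi:\bigwedge W\to\bigwedge V$ be the algebra
homomorphism with $\pi(a'_e)=a_e$ and $\pi(b'_e)=b_e$. For
$\gamma\in\bigwedge V$, define a linear functional on $\bigwedge W$ by
\[
\lambda_\gamma(\eta)=\langle\gamma\wedge\Omega\wedge\pi(\eta)\rangle .
\]
Let $\Lambda_i$ be the span of all functionals
$\lambda_1\circ\iota_{\zeta_1}\circ\dots\circ\iota_{\zeta_l}$ with $l\le i$ and
$\zeta_1,\dots,\zeta_l\in W^*$. Contractions anticommute and square to zero, so
$\dim\Lambda_i\le\binom{2|U|}{\le i}$.

\begin{claim}\label{claim:wick}
If $\gamma\in\bigwedge^iV$, then $\lambda_\gamma\in\Lambda_i$.
\end{claim}
\begin{proof}
We use induction on $i$, the case $i=0$ being clear. By linearity it suffices to
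treat $\gamma\wedge v_\xi$ with $\gamma\in\bigwedge^{i-1}V$. The element
$\iota_\xi(\gamma\wedge\Omega\wedge\pi(\eta))$ has no component of top degree. We
expand it by the product rule, using that $\Omega$ is even and that
$\iota_\xi\circ\pi=\pi\circ\iota_\zeta$ for $\zeta=\xi\circ\pi|_W$. This gives
\[
0=\lambda_{\iota_\xi\gamma}(\eta)+(-1)^{i-1}\lambda_{\gamma\wedge v_\xi}(\eta)
+(-1)^{i-1}\lambda_\gamma(\iota_\zeta\eta).
\]
By induction, both $\lambda_{\iota_\xi\gamma}$ and
$\lambda_\gamma\circ\iota_\zeta$ lie in $\Lambda_i$. Hence so does
$\lambda_{\gamma\wedge v_\xi}$.
\end{proof}

The entry $(S,T)$ of $M_{U,j}(g)$ is the value of $\lambda_{\alpha_S}$ at
$\prod_{e\in T}(a'_e\wedge b'_e)$. By Claim~\ref{claim:wick}, all the functionals
$\lambda_{\alpha_S}$ lie in $\Lambda_{2j}$. The rank is therefore at most
$\dim\Lambda_{2j}$.
\end{proof}

\begin{lemma}\label{lem:slice}
Let $c:E\to\{0,\dots,\Delta\}$, $B\in\N$ and $|\F|>m\Delta$. Then
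\begin{equation}\label{eq:slice}
g_B(y)=\sum_{|X|=k,\ c(X)=B}\det(X)\,y^X
\end{equation}
is $(m\Delta+1)$-narrow. It can be evaluated with $(m+k+\Delta)^{O(1)}$ field
operations.
\end{lemma}

\begin{proof}
The polynomial $g\big((x^{c(e)}y_e)_e\big)$ has degree at most $m\Delta$ in $x$,
and $g_B$ is its coefficient of $x^B$. By interpolation, $g_B$ is an $\F$-linear
combination of its values at $m\Delta+1$ points $x\in\F$. Each such value is the
polynomial $g$ of the pairs $(x^{c(e)}a_e,b_e)$. Apply Lemma~\ref{lem:pfaffian}
and the subadditivity of rank.
\end{proof}

Now let $f\ne0$ be multilinear and let $u:E\to\N$. Let $\nu(u)$ be the minimum of
$u(X)$ over the monomials $y^X$ of $f$. For $a\in\N$, the \emph{layer} $f_{u,a}$
is the sum of the terms of $f$ with $u(X)=\nu(u)+a$. Writing $t^uy$ for
$(t^{u(e)}y_e)_e$, we have
\[
F_u(y,t):=t^{-\nu(u)}f(t^uy)=\sum_{a\ge0}f_{u,a}(y)\,t^a .
\]
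The bound in the next lemma does not depend on $u$.

\begin{lemma}\label{lem:layer}
If $f$ is $N$-narrow, then $f_{u,a}$ is $(a+1)N$-narrow.
\end{lemma}

\begin{proof}
Fix $U$ and $j$, and let $\rho$ be the rank of $M_{U,j}(f)$. The matrix
$M(t)=\sum_aM_{U,j}(f_{u,a})\,t^a$ has entries
\[
\partial^{S\cup T}F_u=t^{u(S)+u(T)-\nu(u)}\cdot(\partial^{S\cup T}f)(t^uy).
\]
It arises from $M_{U,j}(f)$ by a substitution followed by a scaling of rows and
columns, so its rank is at most $\rho$. Its entries lie in the principal ideal
domain $\F(y)[t]$. Hence its columns generate a free module of rank at most
$\rho$, and $M(t)=A(t)A'(t)$ for matrices over $\F(y)[t]$ with inner dimension at
most $\rho$. Comparing coefficients of $t^a$ gives
$M_{U,j}(f_{u,a})=\sum_{i=0}^aA_iA'_{a-i}$, which has rank at most $(a+1)\rho$.
\end{proof}

The lowest $m$ layers at one scale determine the lowest $m$ layers at the next.

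\begin{lemma}\label{lem:double}
Let $u'=2u+\delta$ with $\delta:E\to\{0,1\}$. Let $h=\nu(u')-2\nu(u)$ and
\[
G(y,t)=\sum_{a=0}^{m-1}t^{2a}f_{u,a}(t^\delta y).
\]
Then $0\le h\le m$. The coefficient of $t^i$ in $G$ is zero for $i<h$, and it is
$f_{u',i-h}$ for $h\le i<h+m$.
\end{lemma}

\begin{proof}
Every $X$ satisfies $2u(X)\le u'(X)\le2u(X)+m$, which gives $0\le h\le m$.
Moreover,
\[
t^hF_{u'}(y,t)=t^{-2\nu(u)}f(t^{2u+\delta}y)=F_u(t^\delta y,t^2)
\equiv G(y,t)\pmod{t^{2m}} .
\]
The lemma follows since $h+m\le2m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We may assume that $1\le k\le m$. All solutions have $k$ elements, so after
adding a constant to $w$ we may assume that $w\ge0$. Let
$u(e)=2^mw(e)+2^{e-1}$, and let $b$ be the least integer with $u(e)<2^b$ for all
$e$. If a solution exists, let $X^*$ be the one that minimizes $u$. Then $X^*$
also minimizes $w$, and the last $m$ bits of $u(X^*)$ are its characteristic
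vector. It therefore suffices to compute $u(X^*)$. Put
$n=\max\{n_0,\,m(m\Delta+1)\}$.

\medskip\noindent\emph{Preprocessing.}
We modify the parity system in three steps. None of them makes a dependent set
independent.
\begin{enumerate}
\item If $\F=\mathbb{Q}$, clear denominators. By Hadamard's inequality, every
nonzero minor has at most $\beta$ prime factors, for a computable
$\beta=|I|^{O(1)}$. Reduce all vectors modulo a prime chosen uniformly among the
first $100\beta$ primes. Then $X^*$ becomes dependent with probability at most
$0.01$.
\item Pass to the smallest extension field with at least $100\,bm\,Q(n)$
elements, and call it $\F$. It can be constructed in polynomial time with failure
probability at most $0.01$~\cite{Rab80}.
\item Apply a uniformly random linear map $\F^d\to\F^{2k}$ to all vectors. Then
$X^*$ becomes dependent with probability at most $2k/|\F|\le0.02$.
\end{enumerate}
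Let $f=g_B$ be the polynomial~\eqref{eq:slice} of the new system. All its
monomials are solutions of the original instance. If $X^*$ has remained
independent, then $f\ne0$ and $\nu(u)=u(X^*)$.

\medskip\noindent\emph{Scaling.}
For $0\le i\le b$ let $u_i(e)=\lfloor u(e)/2^{b-i}\rfloor$. Then $u_0=0$,
$u_b=u$, and $u_{i+1}=2u_i+\delta_i$ for some $\delta_i:E\to\{0,1\}$. For each
$i$ we compute $\nu(u_i)$ and circuits of size at most $Q(n)$ for the layers
$f_{u_i,0},\dots,f_{u_i,m-1}$. By Lemmas~\ref{lem:slice} and~\ref{lem:layer}, all
these layers are $n$-narrow.

For $i=0$ we have $\nu(u_0)=0$, and the only nonzero layer is $f$. We learn it by
Theorem~\ref{thm:learn}, with Lemma~\ref{lem:slice} providing the black box. We
pass from $i$ to $i+1$ as follows.
\begin{enumerate}
\item Let $G$ be as in Lemma~\ref{lem:double} for $u_i$ and $\delta_i$. For any
$p\in\F^m$ we can compute $G(p,t)\bmod t^{2m}$, by evaluating the $m$ current
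circuits over $\F[t]/(t^{2m})$. This takes $Q(n)\cdot m^{O(1)}$ field operations.
\item Choose $p\in\F^m$ at random, and let $h\le m$ be the lowest power of $t$ in
$G(p,t)$. If there is none, output ``none''. Set $\nu(u_{i+1})=2\nu(u_i)+h$. Since
$f_{u_{i+1},0}\ne0$, this value is correct with probability at least $1-m/|\F|$.
\item For each $a<m$, the coefficient of $t^{h+a}$ in Step~1 is a black box for
$f_{u_{i+1},a}$. Apply Theorem~\ref{thm:learn} to it. Then discard the old
circuits.
\end{enumerate}
Finally, decode a set from the last $m$ bits of $\nu(u_b)$. Output it if it is a
solution of the original instance, and output ``none'' otherwise.

There are at most $bm+1$ calls to Theorem~\ref{thm:learn} and $b$ executions of
Step~2. The probability that one of them fails is at most $0.03$. Together with
the preprocessing, the total failure probability is below $0.1$. The algorithm
performs $b\cdot Q(n)^{O(1)}$ steps after the preprocessing. Since
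$b\le|I|^{O(1)}$, $\log|\F|\le(|I|+\log Q(n))^{O(1)}$ and
$\tau(n)\le\tau(4+m+\Delta)^{O(1)}$, the running time is as stated.
\end{proof}

\section{Approximating Parity Optimization with a Linear Constraint}
\label{sec:scheme}

We now deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:exact}. As in the
classic scheme for {\sc knapsack}, we round the values and leave the weights
untouched.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m=|E|$ and $\Delta=\lfloor2m/\eps\rfloor$, and scale $w$ and $L$ to
integers. The scheme makes $(m/\eps)^{O(1)}$ calls to Theorem~\ref{thm:exact}. We
repeat each call $O(\log(2m/\eps))$ times and keep the best solution found. Then
all calls are answered optimally with probability at least $\frac12$.

If $\cF=\IS$, let $K=\{0,\dots,m\}$. If $\cF=\bases$, let $K$ contain only the
maximum cardinality of an independent set, which can be computed in deterministic
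polynomial time~\cite{IK22}. For each $V\in\{0\}\cup\{v(e):e\in E\}$, do the
following.
\begin{enumerate}
\item Let $E_V=\{e:v(e)\le V\}$ and $\kappa=\eps V/(2m)$. For $e\in E_V$, let
$c_V(e)=\lfloor v(e)/\kappa\rfloor$ if $V>0$, and let $c_V(e)=0$ if $V=0$. Note
that $c_V(e)\le\Delta$.
\item For each $k\in K$ and $B\in\{0,\dots,m\Delta\}$, solve MEP on $E_V$ with
$c_V$, $k$ and $B$. Use the weights $w$ if $\triangleleft$ is $\le$, and $-w$
otherwise.
\item Keep each returned set $X$ that satisfies $w(X)\triangleleft L$.
\end{enumerate}
Output the kept set of best value, or report infeasibility if no set was kept.
Every kept set is feasible, and the running time is as claimed.

Let $X^*$ be an optimal solution. Let $V$ be the largest value of an element of
$X^*$, or $0$ if $X^*$ is empty. Then $X^*\subseteq E_V$ and $V\le v(X^*)$. The
call with $k=|X^*|$ and $B=c_V(X^*)$ returns a set $X$ with
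$w(X)\triangleleft w(X^*)$, so $X$ is kept. Both $v(X)$ and $v(X^*)$ lie in
$[\kappa B,\kappa(B+m)]$. Therefore
\[
|v(X)-v(X^*)|\le\kappa m=\frac{\eps V}{2}\le\frac{\eps}{2}\,v(X^*).
\]
Since $1-\eps/2\ge1/(1+\eps)$ for $\eps\le1$, the set $X$ is
$(1+\eps)$-approximate for both choices of $\opt$.
\end{proof}

\section{Learning Narrow Polynomials}\label{sec:learn}

In this section we prove Theorem~\ref{thm:learn}. Fix an $n$-narrow polynomial
$f$ in $m\le n$ variables, where $n$ exceeds a sufficiently large constant $n_0$.
Write $\varphi_X=\partial^Xf$. The objects in
Sections~\ref{sec:rules}--\ref{sec:stacks} are defined from $f$ alone, with all
ranks taken over $\F(y)$. Section~\ref{sec:circuit} shows how to compute them.

Order the subsets of $E$ by letting $X\prec X'$ if $\omega(X)<\omega(X')$, where
$\omega(e)=2^{m+1}+2^e$. This is a total order, and $X\prec X'$ implies
$|X|\le|X'|$.

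\subsection{Tests and Rules}\label{sec:rules}

A \emph{test} is a submatrix of some $M_{U,j}(f)$, with its rows and columns
sorted by $\prec$. The \emph{label} of the entry $(S,T)$ is the set $S\cup T$. A
row is a \emph{pivot} if it is not a linear combination of earlier rows, and pivot
columns are defined likewise. The number of pivot rows and the number of pivot
columns both equal the rank of the test.

\begin{lemma}\label{lem:rule}
Let $M$ be a test in which neither row $S$ nor column $T$ is a pivot. Let $M_0$ be
the submatrix formed by the rows before $S$ and the columns before $T$. Let
$A=M[\cS,\cT]$ be a nonsingular submatrix of $M_0$ of maximum size. Then
\begin{equation}\label{eq:rule}
\varphi_{S\cup T}=M[S,\cT]\cdot A^{-1}\cdot M[\cS,T],
\end{equation}
where the right side is $0$ if $A$ is empty. Every entry on the right side has a
label $Z\prec S\cup T$.
\end{lemma}

\begin{proof}
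Write row $S$ as a combination of the earlier rows, with coefficient vector
$\mathbf{r}$. Write column $T$ as a combination of the earlier columns, with
coefficient vector $\mathbf{c}$. Then
\[
M[S,T]=\mathbf{r}^{\top}M_0\,\mathbf{c},\qquad
M[S,\cT]=\mathbf{r}^{\top}M_0[\cdot,\cT],\qquad
M[\cS,T]=M_0[\cS,\cdot]\,\mathbf{c}.
\]
Since $A$ and $M_0$ have the same rank,
$M_0=M_0[\cdot,\cT]\,A^{-1}M_0[\cS,\cdot]$. This gives~\eqref{eq:rule}. The last
assertion holds because $\omega$ is additive on disjoint unions.
\end{proof}

We call~\eqref{eq:rule} a \emph{rule}. Its \emph{head} is $S\cup T$, and its
\emph{body} is the family of labels on the right side. Given a collection of
tests, a set is \emph{reduced} if it contains no head of any of their rules.

\subsection{There Are Few Reduced Sets}

Our next goal is the following lemma.

\begin{lemma}\label{lem:few}
There are $D=O(\log n)$, a collection of tests with $n^{O(\log\log n)}$ entries in
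total, and a family $\cG$ of $n^{O(\log\log n)}$ sets of size at most $D$, with
the following properties. The family $\cG$ is closed under taking subsets, and it
contains all singletons, all labels of the tests, and all reduced sets.
\end{lemma}

We start with a combinatorial fact.

\begin{lemma}\label{lem:clique}
Let $C$ be a set of size $s$, let $q\ge1$, and let $\cH$ be a family of at most
$s^{0.95q}$ subsets of $C$ of size $q$. In time $(s+1)^{O(q)}$ one can list at
most $(s+1)^q$ subsets of $C$, each of size at most $3q\,s^{0.95}$, with the
following property. If $X\subseteq C$ and all $q$-subsets of $X$ belong to $\cH$,
then $X$ is contained in a listed set.
\end{lemma}

\begin{proof}
Let $R=2q\,s^{0.95}$. For $\Phi\subseteq C$ with $|\Phi|\le q$, let
\[
\deg(\Phi)=(q-|\Phi|)!\cdot|\{H\in\cH:\Phi\subseteq H\}|,
\]
and call $\Phi$ \emph{light} if $\deg(\Phi)<R^{q-|\Phi|}$. The empty set is light,
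and no member of $\cH$ is light. For each light $\Phi$ with $|\Phi|<q$, list
\[
C_\Phi=\Phi\cup\{e\in C\setminus\Phi:\ \Phi+e\text{ is not light}\}.
\]
Since $\deg(\Phi)=\sum_{e\in C\setminus\Phi}\deg(\Phi+e)$, fewer than $R$ elements
are added to $\Phi$. Hence $|C_\Phi|\le q+R\le3q\,s^{0.95}$.

Given $X$, take an inclusion-maximal light set $\Phi\subseteq X$. All $q$-subsets
of $X$ lie in $\cH$, so $|\Phi|<q$. By maximality, $X\subseteq C_\Phi$.
\end{proof}

The next lemma covers the reduced subsets of a large set by polynomially many
much smaller sets.

\begin{lemma}\label{lem:shrink}
Let $C\subseteq E$ have size $s>(\log n)^{100}$. There are tests with $n^{O(1)}$
entries in total, whose labels have size at most $110\log n$, and there are
$n^{O(1)}$ subsets of $C$, called its \emph{children}, such that the following
holds. Each child has size at most $s^{0.97}$, and every $X\subseteq C$ that is
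reduced for these tests is contained in a child.
\end{lemma}

\begin{proof}
Let $\ell=\lceil\log n/\log s\rceil$, $j=10\ell$ and $r=100\ell$. Since $s\le n$,
we have
\[
n\le s^\ell\le n^2\qquad\text{and}\qquad\ell\le\log n\le s^{0.01}.
\]
Partition $C$ into at most $s^{0.9}$ blocks of size at most $3s^{0.1}$. A
\emph{window} is a nonempty union of at most $r$ blocks. There are at most
$s^{0.9r}=s^{90\ell}$ windows, and every $r$-subset of $C$ lies in one of them.
Each window $U$ has size at most $300s^{0.11}$, so $2|U|+1\le s^{0.2}$ for large
$n$.

For each window $U$, form the test whose rows are the $j$-subsets of
$C\setminus U$ and whose columns are the $r$-subsets of $U$. These tests have
$s^{O(\ell)}=n^{O(1)}$ entries in total, and their labels have size $110\ell$.
Since $f$ is $n$-narrow, each test has rank at most
\[
n\cdot(2|U|+1)^{2j}\le s^{\ell}\cdot s^{4\ell}=s^{5\ell}.
\]
Let $\cS_U$ be the family of pivot rows of the test of $U$. Let $\cT^*$ be the
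family of sets that are pivot columns in at least one of the tests. Then
\[
|\cS_U|\le s^{5\ell}\le s^{0.95j}\qquad\text{and}\qquad
|\cT^*|\le s^{90\ell}\cdot s^{5\ell}=s^{0.95r}.
\]
Apply Lemma~\ref{lem:clique} to $\cT^*$ and to each $\cS_U$. The children are the
sets listed for $\cT^*$, together with the sets $U\cup C'$ where $U$ is a window
and $C'$ is listed for $\cS_U$. There are $s^{O(\ell)}=n^{O(1)}$ children. Each
has size at most $s^{0.2}+300s^{0.96}$, which is at most $s^{0.97}$ for large $n$.

Let $X\subseteq C$ be reduced. We consider two cases.
\begin{enumerate}
\item Every $r$-subset of $X$ lies in $\cT^*$. Then $X$ is contained in a set
listed for $\cT^*$.
\item Some $r$-subset $T$ of $X$ is not in $\cT^*$. Choose a window
$U\supseteq T$. Column $T$ is not a pivot in the test of $U$. If some $j$-subset
$S$ of $X\setminus U$ were not a pivot row, then $S\cup T\subseteq X$ would be a
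head. Hence all $j$-subsets of $X\setminus U$ lie in $\cS_U$, and
$X\subseteq U\cup C'$ for a set $C'$ listed for $\cS_U$.\qedhere
\end{enumerate}
\end{proof}

To handle small sets $C$, we bound the size of a reduced set. Let
$D=(2^{13}+20)\lceil\log n\rceil$.

\begin{lemma}\label{lem:size}
For every $X\subseteq E$ of size $D$ there is a test whose labels are distinct
subsets of $X$ and which has at least one rule.
\end{lemma}

\begin{proof}
Let $j=\lceil\log n\rceil$, and let $U$ consist of the first $20j$ elements of
$X$. Take all subsets of $U$ as columns, and all $j$-subsets of $X\setminus U$ as
rows. There are $2^{20j}$ columns and $\binom{2^{13}j}{j}\ge2^{13j}$ rows. By the
inequality $\binom{a}{\le b}\le(\mathrm{e}a/b)^b$, the rank is at most
\[
n\binom{40j}{\le2j}\le2^j(20\mathrm{e})^{2j}<2^{13j}.
\]
So some row and some column are not pivots.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
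Build a tree of subsets of $E$ with root $E$. A set of size at most
$(\log n)^{100}$ is a leaf. Any larger set receives the tests and the children of
Lemma~\ref{lem:shrink}. The logarithm of the size is multiplied by at most $0.97$
at each level. Hence the tree has depth $O(\log\log n)$, and it has
$n^{O(\log\log n)}$ nodes.

For each $D$-subset of each leaf, add the test of Lemma~\ref{lem:size}. A leaf has
at most $((\log n)^{100}+1)^D=n^{O(\log\log n)}$ subsets of size at most $D$, and
each added test has at most $2^D=n^{O(1)}$ entries. Thus the total number of
entries is $n^{O(\log\log n)}$, and all labels have size at most $D$.

Let $\cG$ consist of all sets of size at most one, all subsets of labels, and all
subsets of leaves that have size at most $D$. Then $|\cG|=n^{O(\log\log n)}$. By
Lemma~\ref{lem:shrink}, a reduced set is contained in a leaf. By
Lemma~\ref{lem:size}, it has fewer than $D$ elements. Hence it belongs to $\cG$.
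\end{proof}

\subsection{A Family Closed under the Rules}\label{sec:stacks}

We will keep track of the values $\varphi_G$ for $G\in\cG$ while the variables
change one at a time. Changing $y_e$ requires the values $\varphi_{G+e}$, which we
obtain by differentiating rules. This introduces further derivatives, and
applying the rules in an arbitrary order could lead to $n^{\Theta(\log n)}$ of
them. We avoid this by storing each set as a short sequence of pieces, and
rewriting only inside the last two.

\begin{definition}
A \textbf{stack} is a sequence $(G_1,\dots,G_h)$, $h\ge0$, of pairwise disjoint
nonempty members of $\cG$ such that
\begin{equation}\label{eq:stack}
|G_i|+\dots+|G_h|\le(D+1)\cdot(2/3)^{i-1}\qquad\text{for all }i\le h .
\end{equation}
Let $\cD$ be the family of all unions $G_1\cup\dots\cup G_h$ of stacks.
\end{definition}

By~\eqref{eq:stack}, a stack has length at most
$1+\log_{3/2}(D+1)=O(\log\log n)$. Hence
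\[
|\cD|\le|\cG|^{O(\log\log n)}=\tau(n)^{O(1)} .
\]
Every $G\in\cG$ belongs to $\cD$. So does $G+e$ for $e\notin G$, since
$(G,\{e\})$ is a stack when $G$ is nonempty.

\begin{lemma}\label{lem:closed}
For every $X\in\cD\setminus\cG$ there is a rule with head $H\subseteq X$ and the
following property. For every $Z$ in its body and every
$Y'\subseteq X\setminus(H\cup Z)$, we have $Z\cup Y'\in\cD$ and $Z\cup Y'\prec X$.
\end{lemma}

\begin{proof}
Let $(G_1,\dots,G_h)$ be a shortest stack with union $X$. Since $X\notin\cG$, we
have $h\ge2$. The set $G_{h-1}\cup G_h$ is not in $\cG$, as otherwise merging the
last two pieces would give a shorter stack. It is therefore not reduced, and it
contains the head $H$ of some rule. We choose this rule.

Let $Z$ and $Y'$ be as in the statement. Since $Z\prec H$,
\[
\omega(Z\cup Y')<\omega(H)+\omega(X\setminus H)=\omega(X),
\]
so $Z\cup Y'\prec X$.

The sets $G_1\cap Y',\dots,G_h\cap Y',Z$ are pairwise disjoint, have union
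$Z\cup Y'$, and belong to $\cG$. Put $\sigma=|G_{h-1}|+|G_h|$, so that
$\sigma\le(D+1)(2/3)^{h-2}$. The last three sets have total size at most
$\sigma-|H|+|Z|\le\sigma$. Rearrange these three in order of nonincreasing size.
In the resulting sequence of $h+1$ sets, the suffix sums starting at positions
$i\le h-1$ are no larger than those of the original stack. The suffix sums
starting at positions $h$ and $h+1$ are at most $\frac23\sigma$ and
$\frac13\sigma\le(\frac23)^2\sigma$. So~\eqref{eq:stack} holds. Deleting the empty
sets only moves the others to earlier positions, which
preserves~\eqref{eq:stack}. Hence $Z\cup Y'\in\cD$.
\end{proof}

\subsection{Constructing the Circuit}\label{sec:circuit}

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
The algorithm chooses one uniformly random point $p\in\F^m$. Call $p$
\emph{good} if, in every test of Lemma~\ref{lem:few}, every submatrix formed by an
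initial segment of the rows and an initial segment of the columns has the same
rank at $p$ as over $\F(y)$. Let $Q_0=n^{O(\log\log n)}$ be the total number of
entries of the tests. There are $Q_0$ such nonempty submatrices. Each keeps its
rank unless a fixed nonzero minor, of degree at most $mQ_0$, vanishes at $p$. The
tests depend only on $f$, so $p$ is good with probability at least
$1-mQ_0^2/|\F|$. We assume from now on that $p$ is good. For other $p$, the
algorithm is stopped if it reaches its time bound, and it then outputs the zero
circuit.

\medskip\noindent\emph{Finding the rules.}
Since $f$ is multilinear,
\[
\varphi_X(p)=\sum_{X'\subseteq X}(-1)^{|X\setminus X'|}f(p+\mathbf{1}_{X'}).
\]
For $|X|\le D$ this takes $n^{O(1)}$ queries, so we can evaluate every test at
$p$. As $p$ is good, Gaussian elimination at $p$ finds the true pivots. We can
thus build the tree of Lemma~\ref{lem:few} from the root down, and then list
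$\cG$. For each rule we choose $A$ to be a largest submatrix of $M_0$ that is
nonsingular at $p$. As $p$ is good, this is a valid choice in
Lemma~\ref{lem:rule}. Consequently each rule, with head $H$, is a polynomial
identity
\begin{equation}\label{eq:cleared}
\det A\cdot\varphi_H=M[S,\cT]\cdot\operatorname{adj}(A)\cdot M[\cS,T]
\qquad\text{with}\qquad(\det A)(p)\ne0 .
\end{equation}
By enumerating all stacks, we list $\cD$ and find the rule of
Lemma~\ref{lem:closed} for each $X\in\cD\setminus\cG$. All this takes
$\tau(n)^{O(1)}$ steps.

\medskip\noindent\emph{Applying the rules.}
Let $x=(x_1,\dots,x_m)$ be the inputs of the circuit, and let
$R=\F[x][\theta]/(\theta^{m+1})$. We represent an element of $R$ by $m+1$ gates,
one for each power of $\theta$. As in Strassen's method~\cite{Str73}, the variable
$\theta$ lets us avoid divisions.

\begin{claim}\label{claim:extend}
Let $q\in R^m$ satisfy $q\equiv p\pmod\theta$. Given gates for $\varphi_G(q)$ for
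all $G\in\cG$, we can compute $\varphi_X(q)$ for all $X\in\cD$ with
$\tau(n)^{O(1)}$ further gates.
\end{claim}
\begin{proof}
Process the sets $X\in\cD\setminus\cG$ in increasing order under $\prec$. Take the
rule of Lemma~\ref{lem:closed}, with head $H$, and let $Y=X\setminus H$. We work
in the ring
\[
R_Y=R[z_e:e\in Y]\big/(z_e^2:e\in Y),
\]
and set $z_e=0$ for $e\notin Y$. Since $|Y|\le D+1$, one operation in $R_Y$ costs
$n^{O(1)}$ gates. By multilinearity, every set $Z$ satisfies
\begin{equation}\label{eq:taylor}
\varphi_Z(q+z)=\sum_{Y'\subseteq Y\setminus Z}\varphi_{Z\cup Y'}(q)\,z^{Y'} .
\end{equation}
If $Z$ is in the body of the rule, then by Lemma~\ref{lem:closed} all coefficients
in~\eqref{eq:taylor} are already available. We can therefore evaluate $\det A$
and the right side of~\eqref{eq:cleared} at $q+z$. Here we use that determinants
have division-free circuits of polynomial size over any commutative
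ring~\cite{Ber84}.

We have $(\det A)(q+z)=(\det A)(p)\cdot(1-\zeta)$, where $(\det A)(p)$ is a known
nonzero constant and $\zeta$ lies in the ideal generated by $\theta$ and the
$z_e$. Since $\zeta^{m+D+2}=0$, the inverse of $1-\zeta$ is
$\sum_{i\le m+D+1}\zeta^i$. Thus~\eqref{eq:cleared} yields $\varphi_H(q+z)$.
By~\eqref{eq:taylor}, its coefficient of $z^Y$ is $\varphi_X(q)$.
\end{proof}

\noindent\emph{Moving from $p$ to $x$.}
For $0\le i\le m$, let $q^{(i)}\in R^m$ have coordinates $p_e+\theta(x_e-p_e)$
for $e\le i$, and $p_e$ for $e>i$. The values $\varphi_G(q^{(0)})=\varphi_G(p)$,
$G\in\cG$, are constants obtained from the black box. By multilinearity,
\[
\varphi_G(q^{(i)})=
\begin{cases}
\varphi_G(q^{(i-1)}) & \text{if } i\in G,\\[2pt]
\varphi_G(q^{(i-1)})+\theta(x_i-p_i)\,\varphi_{G+i}(q^{(i-1)}) & \text{if } i\notin G.
\end{cases}
\]
Since $G+i\in\cD$, Claim~\ref{claim:extend} supplies every value on the right.
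After $m$ rounds we have $\varphi_\emptyset(q^{(m)})$, which is
$f(p+\theta(x-p))$ modulo $\theta^{m+1}$. This polynomial has degree at most $m$
in $\theta$, so the truncation loses nothing. The sum of its $m+1$ coefficients is
its value at $\theta=1$, namely $f(x)$.

The size of the circuit, the number of steps and the quantity $mQ_0^2$ are all
$\tau(n)^{O(1)}$. Let $Q(n)\ge n$ be a common upper bound of this form.
\end{proof}

\section{Discussion}\label{sec:discussion}

We have shown that a linear constraint can be added to matching, linear matroid
intersection and linear matroid parity at an almost polynomial cost in $1/\eps$,
without any violation of the constraint. The exponential lower bound
of~\cite{DKS24} thus depends in an essential way on the absence of a linear
representation. The scaling argument uses the parity system only through
Lemma~\ref{lem:slice}. It therefore finds a minimum-weight monomial of any narrow
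polynomial that can be evaluated over a sufficiently large field.

We do not obtain a Fully PTAS. The exponent $(\log\log n)^2$ is the product of the
depth of the tree in Lemma~\ref{lem:few} and the length of a stack. Everything
outside Theorem~\ref{thm:learn} has polynomial overhead. A polynomial bound on
$Q(n)$ would therefore give a randomized Fully PTAS for every problem in
Table~\ref{tab:results}.

Our algorithms are randomized. Let both $v$ and $w$ count red edges, and let
$\eps<1/|E|$. Then a scheme for $(\max,\bases,\le)$-POL decides {\sc exact
matching}. A deterministic version of Theorem~\ref{thm:main} would thus solve that
problem deterministically in almost polynomial time. For recent work in this
direction, see Goel~\cite{Goe26} on general graphs and Du~\cite{Du26} on bipartite
graphs.

\end{document}
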